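\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\overline{#1}}

\begin{document}

\title{Smooth renormings of a Banach space need not be dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B03; 46B26; Secondary 46E15; 46T20}

\keywords{$C^{k}$-smooth norm, polyhedral norm, approximation of norms,
$\sigma$-discrete compact space, renorming}


\begin{abstract}
We construct a $\sigma$-discrete compact space $K$ such that $C(K)$, which
admits $C^\infty$-smooth norms and polyhedral norms, has equivalent norms
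arbitrarily far from every twice G\^ateaux differentiable norm and from
every polyhedral norm.

This answers a question of H\'ajek and Haydon and gives a negative solution,
for all $2\le k\le\infty$, to the problem of $C^k$-smooth approximation of norms.
\end{abstract}

\maketitle

\section{Introduction}

In renorming theory, one good norm usually produces a dense set of them.
For instance, if a real Banach space has an equivalent strictly convex or LUR
norm, then all its equivalent norms are limits, uniformly on bounded sets, of
norms of the same kind \cite[Section II.4]{dgz}. It has long been asked
whether smoothness behaves in the same way. If $X$ has an equivalent
$C^k$-smooth norm, is every equivalent norm on $X$ a limit of $C^k$-smooth
ones? (See \cite{HaTa}, \cite{HR}, and cf.\ \cite[Problem 114]{HJ}.)

For separable spaces the answer is positive. After the work of Deville, Fonf
and H\'ajek \cite{dfh1}, \cite{dfh2}, this was proved for all $k$ by H\'ajek
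and Talponen \cite{HaTa}. H\'ajek and Russo \cite{HR} then showed that, in the
presence of a Schauder basis, the error can be made to decay at any prescribed
rate along the tails of the basis. Polyhedral norms are likewise dense in
every separable space which has one \cite{dfh2}.

The nonseparable results in the literature point in the same direction. When
$X^*$ has a dual LUR norm, the $C^1$-smooth norms are dense
\cite[Section II.4]{dgz}. H\'ajek and Proch\'azka \cite{hp} constructed LUR
norms that are limits of $C^k$-smooth norms, on WCG spaces with a $C^k$-smooth
norm and on $C([0,\alpha])$. Bible and Smith \cite{bis} proved that both
$C^\infty$-smooth and polyhedral norms are dense on $c_0(\Gamma)$. Smith and
Troyanski \cite{st} extended this to certain spaces with a symmetric basis and
to some $C(K)$ spaces with $K$ scattered of arbitrarily large height.

A natural test class was singled out by H\'ajek and Haydon. Recall that a
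topological space is \textit{$\sigma$-discrete} if it is a countable union of
relatively discrete subsets. They proved that, for a $\sigma$-discrete compact
space $K$, the supremum norm of $C(K)$ is a limit of $C^\infty$-smooth norms,
and they asked whether the same holds for every equivalent norm
\cite[Theorem 2 and the closing remarks]{haha}.

\medskip

In this note we answer their question, and with it the general problem for
$k\geq2$, in the negative. No additional set-theoretic axiom is used.

\begin{thm}\label{thm:main}
There is a $\sigma$-discrete compact Hausdorff space $K$ with the following
property. For every $D\geq1$ there is an equivalent norm $|\cdot|$ on $C(K)$
such that no norm $g$ satisfying
\[
|x|\le g(x)\le D\,|x|\qquad\text{for }x\in C(K)
\]
is twice G\^ateaux differentiable on $C(K)\setminus\{0\}$.
\end{thm}

Thus $C(K)$ has a $C^\infty$-smooth norm, but its norms cannot all be
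approximated by $C^2$-smooth ones, even up to a fixed multiplicative constant.
In the last section we obtain the same conclusion for polyhedral norms.

Let us describe the proof, which occupies the next section. Like the argument
of \cite{HR}, it treats heads and tails on different scales and
iterates this along nested tails, so that on each tail the unwanted terms of a
supremum are too small to matter. There this serves to build a good
approximation. Here it serves to show that a given approximation must remain
good on smaller and smaller tails. Our norms are essentially suprema of
averages over finite sets. We cut these sets into large heads and thin tails,
in such a way that the tails form a new copy of the whole family. The heads
receive much larger coefficients than the tails, and they select the tails
that are seen. A convex function close to the supremum of the averages is
then, after rescaling, almost as close to it on a suitable copy of arbitrarily
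small diameter. The nested copies shrink to a point where the function has no
second derivative.

The suitable copy is found by a maximality argument of the kind used by James
\cite{james}, Partington \cite{part} and Haydon \cite{haydon}. It depends on
the function, so $K$ must contain all candidates in advance. We arrange this
with almost disjoint families, in the spirit of the examples of Johnson and
Lindenstrauss \cite{jl} and of Ciesielski and Pol \cite{cp}.

\section{Proof of the main result}

We write $\N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. The symbol $\|\cdot\|$
stands for the supremum norm, or for the corresponding operator norm. A
\textit{Boolean space} is a locally compact Hausdorff space with a base of
compact open sets. A \textit{pattern} on such a space is a continuous,
compactly supported function with values in $\{-1,0,1\}$.

The first part of the proof is the construction of $K$. It uses only one
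topological operation.

\begin{lem}\label{lem:glue}
Let $Y$ and $W_j$, $j\in\N$, be Boolean spaces and let
$\{A_\alpha\}_{\alpha\in\Gamma}$ be infinite subsets of $\N$ with pairwise
finite intersections. For every $\alpha$, let $\pi_\alpha$ be a continuous map
into $Y$, defined on an open subset of $\bigsqcup_{j\in A_\alpha}W_j$ that
meets each $W_j$ in a compact set. Put
\[
W:=\Bigl(\bigsqcup_{j\in\N}W_j\Bigr)\sqcup(\Gamma\times Y).
\]
Then the compact open subsets of the spaces $W_j$, together with the sets
\[
O_{\alpha,n}:=(\{\alpha\}\times O)\cup
\Bigl(\pi_\alpha^{-1}(O)\setminus\bigcup_{j<n}W_j\Bigr)
\qquad(O\subseteq Y\text{ compact open},\ n\in\N),
\]
form a base of compact open sets for a Hausdorff topology on $W$. Each $W_j$
is a clopen subspace, and $\Gamma\times Y$ is a closed subspace which is a
topological sum of copies of $Y$.

For $y\in C_0(Y)$, let $E_\alpha y$ be equal to $y$ on $\{\alpha\}\times Y$,
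to $y\circ\pi_\alpha$ on the domain of $\pi_\alpha$, and to $0$ elsewhere.
Then $E_\alpha:C_0(Y)\to C_0(W)$ is a linear isometry that maps patterns to
patterns.
\end{lem}

\begin{proof}
The set $O_{\alpha,n}\cap W_j$ is compact and open in $W_j$, and it is empty
for $n>j$. We have
$O_{\alpha,n}\cap O'_{\alpha,n'}=(O\cap O')_{\alpha,\max\{n,n'\}}$. For
$\alpha\ne\beta$, the set $O_{\alpha,n}\cap O'_{\beta,n'}$ lies in finitely
many $W_j$, and it is empty when $n$ is large. Hence we have a base for a
Hausdorff topology, and the assertions on $W_j$ and $\Gamma\times Y$ follow.

In a cover of $O_{\alpha,n}$ by basic sets, finitely many members
$O^i_{\alpha,n_i}$ cover $\{\alpha\}\times O$. They also cover
$O_{\alpha,n}\cap W_j$ for all $j\geq\max_i n_i$, and the remaining sets
$O_{\alpha,n}\cap W_j$ are finitely many and compact. So $O_{\alpha,n}$ is
compact. The last assertion holds because
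$E_\alpha\one_O=\one_{O_{\alpha,1}}$ and the functions $\one_O$ span a dense
subspace of $C_0(Y)$.
\end{proof}

We shall say that $W$ is obtained by \textit{gluing} $Y$ to the spaces $W_j$
along the maps $\pi_\alpha$. In this way we build two Boolean spaces: $T$,
whose isolated points index the averages, and $Z$, where the averages are
taken.

Let $T_0$ be a single point. Suppose that $T_{l-1}$ has been defined and has
at most $\mathfrak c$ compact open subsets. A \textit{request} of level $l$
consists of
\begin{itemize}
\item a sequence $\{V_j\}_{j\in\N}$ of nonempty compact open subsets of $T_{l-1}$;
\item a colouring of $\N$ with finitely many colours;
\item a matrix $(a_{ji})_{j,i\in\N}$ of nonnegative numbers with
$\sup_j\sum_i a_{ji}<\infty$.
\end{itemize}
There are $\mathfrak c$ requests. Let $\Gamma_l$ be the set of all triples
$\alpha$ formed by a request of level $l$, a countable ordinal (the
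\textit{stage} of $\alpha$) and a real number. Since
$|\Gamma_l|=\mathfrak c$, there are infinite sets $A_\alpha\subseteq\N$,
$\alpha\in\Gamma_l$, with pairwise finite intersections. Rosenthal's lemma
\cite{ros} says that, for a matrix as above, every infinite subset of $\N$ has
an infinite subset $A$ such that $\sum_{i\in A\setminus\{j\}}a_{ji}\le1$ for
$j\in A$. Hence, shrinking $A_\alpha$, we may assume that for the request of
$\alpha$
\begin{equation}\label{eq:ros}
A_\alpha\text{ is monochromatic and}\quad
\sum_{i\in A_\alpha\setminus\{j\}}a_{ji}\le1\quad\text{for }j\in A_\alpha.
\end{equation}
We obtain $T_l$ by gluing a single point to the spaces $\{j\}\times T_{l-1}$
along the constant maps with domains
$\bigcup_{j\in A_\alpha}\{j\}\times V_j$. The new points are identified with
the elements of $\Gamma_l$, so that
\[
U_\alpha:=\{\alpha\}\cup\bigcup_{j\in A_\alpha}\{j\}\times V_j
\]
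is compact and open in $T_l$. The space $T_l$ again has at most $\mathfrak c$
compact open subsets.

Let $T:=\bigsqcup_{l\geq0}T_l$ and let $\widehat T=T\cup\{\infty\}$ be its
one-point compactification. Functions in $C_0(T)$ are extended by $0$ at
$\infty$. Put $\Sigma_0:=T_0$ and
$\Sigma_l:=\N\times\Sigma_{l-1}\subseteq T_l$. Then
$\Sigma:=\bigcup_l\Sigma_l$ is a countable dense set of isolated points of $T$.

To each $\sigma\in\Sigma$ we attach a finite set $R_\sigma$. It is a single
point for $\sigma\in\Sigma_0$, and
\[
R_{(j,\sigma)}:=\{j\}\times[2^j]\times R_\sigma .
\]
Note that $|R_\sigma|$ is a power of $2$. Let $Z^0_l$ be the discrete space
$\bigsqcup_{\sigma\in\Sigma_l}R_\sigma$ and let $Z^0:=\bigsqcup_lZ^0_l$.

The space $Z$ will be glued to itself, so we construct it by transfinite
recursion. We define Boolean spaces $Z^\xi=\bigsqcup_{l\geq0}Z_l^\xi$,
$\xi\le\omega_1$, each with at most $\mathfrak c$ compact open subsets, such
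that $Z^\zeta_l$ is an open subspace of $Z^\xi_l$ for $\zeta<\xi$. Together
with them we define maps $\pi_\alpha$, $\alpha\in\Gamma_l$.

Suppose that $\xi<\omega_1$ and $Z^\xi$ is known. A \textit{plan} of level
$l\geq1$ over $Z^\xi$ is a sequence $\{(f_j,B_j,I_j)\}_{j\in\N}$, where
\begin{itemize}
\item $f_j$ is a pattern on $Z^\xi_{l-1}$;
\item $B_j$ is a compact open subset of $Z^\xi_{l-1}$ on which $f_j$ vanishes;
\item $I_j\subseteq[2^j]$, each $|I_j|$ is a power of $2$, and $|I_j|\to\infty$.
\end{itemize}
There are at most $\mathfrak c$ plans. Using the real coordinate, we assign a
plan to every $\alpha\in\Gamma_l$ of stage $\xi$, so that every pair of a
request and a plan occurs at this stage.

For such an $\alpha$, choose a map $j\mapsto\sigma_j$ from $A_\alpha$
\emph{onto} $\Sigma$ with $|R_{\sigma_j}|\le|I_j|$. This is possible because
$|I_j|\to\infty$ and $|R_\sigma|=1$ for $\sigma\in\Sigma_0$. Choose also
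surjections $\phi_j:I_j\to R_{\sigma_j}$, each with fibres of equal size. For
$j\in A_\alpha$, $r\in[2^j]$ and $z\in B_j\cup\{f_j\ne0\}$, set
\begin{equation}\label{eq:pi}
\pi_\alpha(j,r,z):=
\begin{cases}
(\sigma_j,f_j(z)) & \text{if }f_j(z)\ne0\text{ and }r\notin I_j,\\
(\phi_j(r),f_j(z)) & \text{if }f_j(z)\ne0\text{ and }r\in I_j,\\
(\infty,1) & \text{if }z\in B_j.
\end{cases}
\end{equation}
This is a locally constant map into $(\widehat T\sqcup Z^0)\times\{-1,1\}$.
Its first two lines describe the head and the tail mentioned in the
Introduction.

Suppose now that $0<\xi\le\omega_1$ and that all earlier stages are done. The
increasing union $Z^{<\xi}:=\bigcup_{\zeta<\xi}Z^\zeta$ is a Boolean space in
which every $Z^\zeta$ is open. Let $Z^\xi_0:=Z^0_0$. For $l\geq1$, we obtain
$Z^\xi_l$ by gluing $(\widehat T\sqcup Z^{<\xi})\times\{-1,1\}$ to the spaces
$\{j\}\times[2^j]\times Z^\xi_{l-1}$ along the maps $\pi_\alpha$, where
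$\alpha\in\Gamma_l$ has stage less than $\xi$. By induction on $l$, the
description of the base in Lemma \ref{lem:glue} shows that $Z^\zeta_l$ is an
open subspace of $Z^\xi_l$ for $\zeta<\xi$, and that $Z^\xi_l$ has at most
$\mathfrak c$ compact open subsets. This completes the recursion, and we put
\[
Z:=Z^{\omega_1},\qquad Z_l:=Z_l^{\omega_1},\qquad
Y:=(\widehat T\sqcup Z)\times\{-1,1\}.
\]
Plans over $Z$ are defined as above.

\begin{lem}\label{lem:Z}
\textup{(a)} For $l\geq1$, the space $Z_l$ is obtained by gluing $Y$ to the
spaces $\{j\}\times[2^j]\times Z_{l-1}$ along the maps $\pi_\alpha$,
$\alpha\in\Gamma_l$.

\textup{(b)} Every pair of a request and a plan of level $l$ over $Z$ belongs
to uncountably many $\alpha\in\Gamma_l$.

\textup{(c)} The spaces $T$ and $Z$ are $\sigma$-discrete.
\end{lem}

\begin{proof}
By induction on $l$, every point of $Z_l$ lies in some $Z_l^\xi$ with
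$\xi<\omega_1$. So $Z=Z^{<\omega_1}$, which gives (a). It also follows that
any countable family of compact subsets of $Z$ lies in a single $Z^\xi$ with
$\xi<\omega_1$. Hence a plan over $Z$ is a plan over $Z^\xi$ for all large
countable $\xi$, and (b) follows.

The class of $\sigma$-discrete spaces is stable under topological sums and
countable unions of subspaces. So $T$ and $\widehat T$ are $\sigma$-discrete.
Define subsets $H^n=\bigsqcup_lH^n_l$ of $Z$ by $H^0:=\emptyset$,
$H_0^{n+1}:=Z_0$ and
\[
H^{n+1}_l:=\bigcup_j\bigl(\{j\}\times[2^j]\times H^{n+1}_{l-1}\bigr)\cup
\bigl(\Gamma_l\times(\widehat T\sqcup H^n)\times\{-1,1\}\bigr).
\]
By induction on $n$ and then on $l$, these sets are $\sigma$-discrete. By
induction on $\xi$ and then on $l$, we have $Z^\xi_l\subseteq\bigcup_nH^n$.
This proves (c).
\end{proof}

Let $K$ be the one-point compactification of $T\sqcup Z$. It is
$\sigma$-discrete. We shall work in the hyperplane
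\[
X:=C_0(T\sqcup Z)
\]
of $C(K)$, whose elements are written as pairs $(e,h)$ with $e\in C_0(T)$ and
$h\in C_0(Z)$. The space $X$ is the $c_0$-sum of its subspaces
$X_l:=C_0(T_l\sqcup Z_l)$. For $\alpha\in\Gamma_l$, Lemma \ref{lem:glue}
provides an isometry $E_\alpha:C_0(Y)\to C_0(Z_l)$. For $\sigma\in\Sigma$ and
$h\in C_0(Z)$, let
\[
e_\sigma:=(\one_{\{\sigma\}},0),\qquad
\av h(\sigma):=\frac1{|R_\sigma|}\sum_{z\in R_\sigma}h(z),\qquad
q(h):=\sup_{\sigma\in\Sigma}|\av h(\sigma)|.
\]
The norms that cannot be approximated are
\[
|(e,h)|_n:=\max\bigl\{q(h),\,2^{-n}\|(e,h)\|\bigr\},
\]
for large $n$.

For a fixed level $l\geq1$, consider the clopen sets
\[
\Delta_j:=(\{j\}\times T_{l-1})\sqcup(\{j\}\times[2^j]\times Z_{l-1}).
\]
Let $J_j:X_{l-1}\to X_l$ be the linear isometry for which $J_j(e,h)$ equals
$e(\tau)$ at $(j,\tau)$, equals $h(z)$ at $(j,r,z)$, and vanishes off
$\Delta_j$. The average of $J_j(e,h)$ over $R_{(j,\sigma)}$ is
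$\av h(\sigma)$. For $I\subseteq[2^j]$, we denote by $J_j^Ih$ the vector that
agrees with $J_j(0,h)$ at the points $(j,r,z)$ with $r\in I$ and vanishes
elsewhere.

If $G$ is a function on $X$ and $0\le l\le L$, an \textit{$L$-descendant} of
$G$ of level $l$ is a function $G\circ J$, where $J:X_l\to X_L$ is a
composition of $L-l$ maps of the form $J_j$. Each of the following two facts
will be used twice.

\begin{fact}\label{fact:descent}
Let $P$ assign a number in $[0,M]$ to every $L$-descendant of $G$, and let
$L\delta>M$. Then there is an $L$-descendant $F$ of level $l\geq1$ such that
$P(F\circ J_j)\geq P(F)-\delta$ for all $j$.
\end{fact}

\begin{proof}
Otherwise we could pass from level $L$ to level $0$, decreasing $P$ by more
than $\delta$ at each step.
\end{proof}

\begin{fact}\label{fact:select}
Let $l\geq1$ and $\delta>0$. Suppose we are given nonempty compact open sets
$V_j\subseteq T_{l-1}$, a finite colouring of $\N$, a plan of level $l$ over
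$Z$, and a bounded sequence $\{u_j\}$ in $X_l^*$. Then there is
$\alpha\in\Gamma_l$, with these sets $V_j$ and this plan, such that $A_\alpha$
is monochromatic and
\[
|u_j(x)-u_j(x\cdot\one_{\Delta_j})|\le\delta\qquad\text{for }j\in A_\alpha,
\]
whenever $x$ is $(0,E_\alpha y)$ or $(\one_{U_\alpha},E_\alpha y)$ with
$\|y\|\le1$.
\end{fact}

\begin{proof}
Regard the $u_j$ as measures, and complete the request with the matrix
$a_{ji}:=|u_j|(\Delta_i)/\delta$. The closed sets
$\{\alpha\}\sqcup(\{\alpha\}\times Y)\subseteq T_l\sqcup Z_l$ are pairwise
disjoint. By Lemma \ref{lem:Z}(b), there is $\alpha$ with the given request
and plan for which this set is null for every $|u_j|$. Outside this set, $x$
is supported in $\bigcup_{i\in A_\alpha}\Delta_i$, so \eqref{eq:ros} applies.
\end{proof}

We turn to the second part of the proof. The next definition isolates a weak
sense in which a convex function can resemble a supremum of averages. We say
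that $h\in C_0(Z)$ \textit{lives over} $V\subseteq T$ if $h$ vanishes on
$R_\sigma$ for every $\sigma\in\Sigma\setminus V$.

\begin{defn}
A \textit{test} is a pair $(V,f)$, where $V\subseteq T$ is nonempty, compact
and open, and $f$ is a pattern on $Z$ that lives over $V$. Its \textit{value}
and its \textit{loss} are, respectively,
\[
\sup_{\sigma\in V\cap\Sigma}\av f(\sigma)\qquad\text{and}\qquad
\sup_{\sigma\in V\cap\Sigma}\bigl(1-\av{|f|}(\sigma)\bigr).
\]
A convex Lipschitz function $G:X\to\R$ is \textit{$\eta$-good} if
\begin{itemize}
\item[(G1)] $G(0)<0\le G(e_\sigma)$ for every $\sigma\in\Sigma$;
\item[(G2)] there is $\lambda_0>0$ such that $G(\one_V,f)\le c+\eta$ for every
test $(V,f)$ with value $c$ and loss at most $\lambda_0$.
\end{itemize}
\end{defn}

The maps $J_j$ preserve tests, their values and their losses. Hence a
descendant of level $l$ of an $\eta$-good function satisfies (G1) and (G2)
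inside $X_l$, with the same constants.

First we show that a norm within a fixed factor of $|\cdot|_n$ gives rise to a
good function.

\begin{lem}\label{lem:start}
Let $D\geq1$ and $n>100D$. If $g$ is a norm on $X$ with
$|\cdot|_n\le g\le D|\cdot|_n$, then there are a linear operator
$\Psi:X\to X$ with $\|\Psi\|\le1$ and numbers $a>0$, $b\in\R$ such that
$a\,g\circ\Psi+b$ is $\frac14$-good.
\end{lem}

\begin{proof}
Let $\delta:=1/100$. For an $n$-descendant $F$ of $g$ of level $l$, put
\[
P(F):=\sup\bigl\{F(0,f)/q(f):f\text{ is a pattern on }Z_l,\
q(f)\geq2^{-l}\bigr\}.
\]
For such patterns $|(0,f)|_n=q(f)$, and the maps $J_j$ preserve $|\cdot|_n$.
So $1\le P(F)\le D$. Take $F=g\circ J$ and $l$ from Fact \ref{fact:descent},
and let $p:=P(F)$. For every $j$ there is a pattern $f_j$ on $Z_{l-1}$ with
\[
q(f_j)\geq2^{1-l}\qquad\text{and}\qquad
F(J_j(0,f_j))\geq(p-2\delta)\,q(f_j).
\]

For $j\geq2$, split $[2^j]$ into four sets $I$ of equal size. The mean of the
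four vectors $J_j^{[2^j]\setminus I}f_j$ is $\frac34J_j(0,f_j)$. So for one of
these sets, say $I_j$, the vector $x_j:=J_j^{[2^j]\setminus I_j}f_j$ satisfies
\[
F(x_j)\geq\tfrac34(p-2\delta)\,q(f_j).
\]
Choose $u_j\in\partial F(x_j)$. Put $I_1:=\{1\}$, $u_1:=0$ and
$B_j:=\emptyset$ for all $j$, and take arbitrary sets $V_j$. Since
$2^{1-l}\le q(f_j)\le1$, there is a finite colouring in which $1$ has a colour
of its own and $q(f_i)\geq(1-\delta)q(f_j)$ whenever $i$ and $j$ have the same
colour. Let $\alpha$ be given by Fact \ref{fact:select}, applied with
$2^{-l}\delta$ in place of $\delta$, and let
$\rho:=\sup_{j\in A_\alpha}q(f_j)$. Define $\Phi:X\to X_l$ by
$\Phi(e,h):=(0,E_\alpha y)$, where
\[
y(\tau,\nu):=\nu e(\tau),\qquad y(z,\nu):=\nu h(z)\qquad
(\tau\in\widehat T,\ z\in Z,\ \nu=\pm1).
\]

Every $\sigma\in\Sigma$ equals $\sigma_j$ for some $j\in A_\alpha$. By
\eqref{eq:pi}, $\Phi e_\sigma$ agrees with $x_j$ on $\Delta_j$. As $p\geq1$
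and $\rho\geq2^{1-l}$, the subgradient inequality gives
\[
F(\Phi e_\sigma)\geq F(x_j)-2^{-l}\delta\geq\tfrac34(1-4\delta)\,p\rho .
\]

Next, let $(V,f)$ be a test with value $c$. Then
$\Phi(\one_V,f)=(0,\tilde f)$ for a pattern $\tilde f$ on $Z_l$. If
$j\in A_\alpha$ and $\sigma_j\in V$, then
\[
\av{\tilde f}(j,\sigma)=\av{f_j}(\sigma)\cdot\frac{3+\av f(\sigma_j)}4
\qquad(\sigma\in\Sigma_{l-1}).
\]
At least one $j$ is of this kind, and for all other $j$ these averages vanish.
Hence $2^{-l}\le q(\tilde f)\le\frac14\rho(3+c)$, and so
$F(\Phi(\one_V,f))\le\frac14p\rho(3+c)$. Since $12\delta<\frac14$, the function
\[
\frac4{p\rho}\,F\circ\Phi-\frac{11}4
\]
is $\frac14$-good, and we may take $\Psi:=J\circ\Phi$.
\end{proof}

The next proposition is the main step. It says that a good function reproduces
itself on an arbitrarily small set, with an arbitrarily small increase of
$\eta$.

\begin{prop}\label{prop:step}
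Let $0<\eta<\eta'\le\frac12$, let $G$ be $\eta$-good, and let $\varepsilon>0$
and $L_0\in\N$. Then there are $L\geq L_0$, $s\in(0,\varepsilon]$, a vector
$x\in X_L$ with $\|x\|\le1$, and a linear operator $\Phi:X\to X_L$ with
$\|\Phi\|\le2s$, such that:
\begin{itemize}
\item[(a)] $y\mapsto a\,G(x+\Phi y)+b$ is $\eta'$-good for some $a>0$ and $b\in\R$;
\item[(b)] $G(x+\Phi e_\sigma)\geq G(x)+s/4$ for every $\sigma\in\Sigma$;
\item[(c)] $G(x+\Phi y)\geq-\varepsilon$ whenever $\|y\|\le2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $M\geq1$ be a Lipschitz constant of $G$ and let $\lambda_0$ be as in (G2).
Note that $G\le M$ on the unit ball, because $G(0)<0$. Fix
\[
\gamma:=\min\Bigl\{\frac{\eta'-\eta}{10},\lambda_0,\varepsilon\Bigr\},\qquad
s:=\frac\gamma{10M},\qquad t:=s^2,\qquad\theta:=2^{-N},\qquad
\delta:=\gamma t\theta,
\]
where $N\in\N$ is so large that $\theta\le s^3$. The numbers $s$ and $t$ will
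be the scales of the heads and of the tails, and $\theta$ will be the relative
size of the tails.

\smallskip
\textit{Step 1: the quantity to be maximised.} A \textit{configuration} of
level $l$ is a tuple $(V,B,f,c,\lambda)$ of the following kind. The sets
$\emptyset\ne V\subseteq T_l$ and $B\subseteq Z_l$ are compact and open, $f$
is a pattern on $Z_l$ vanishing on $B$, both $f$ and $\one_B$ live over $V$,
and the numbers $c\in[-1,1]$ and $\lambda\geq0$ satisfy
\begin{equation}\label{eq:conf}
\av{|f|}+\frac{\av{\one_B}}{1-\theta}\geq1-\lambda
\qquad\text{and}\qquad\av f\le c\,\av{|f|}\qquad\text{on }V\cap\Sigma.
\end{equation}
These conditions persist if $c$ or $\lambda$ is increased. The \textit{vector}
of the configuration is $(\one_V,tf-s\one_B)$, and its \textit{score} for a
function $F$ on $X_l$ is
\[
F(\one_V,tf-s\one_B)-tc-\lambda/s .
\]
The maps $J_j$ carry configurations of level $l-1$ to configurations of level
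$l$, with the same $c$ and $\lambda$.

For a descendant $F$ of $G$, let $P(F)$ be the supremum of the scores. Clearly
$P(F)\le2M$. By convexity and (G1), one of the two configurations
$(\{\sigma\},\emptyset,\pm\one_{R_\sigma},\pm1,0)$ has nonnegative score, so
$P(F)\geq0$. Choose $L\geq L_0$ with $L\delta>2M$. Take $F=G\circ J$ and $l$
from Fact \ref{fact:descent}, and let $p:=P(F)\geq0$. As $J$ is a linear
isometry into $X_L$, it is enough to find $x\in X_l$ and $\Phi:X\to X_l$ that
satisfy the conclusion with $F$ in place of $G$.

We claim that every configuration of level $l$ with $\lambda+\theta\le\gamma$
satisfies
\begin{align}
F(\one_V,0)&\le p+\lambda/s+t,\label{eq:A}\\
F(\one_V,f-\one_B)&\le c+\eta+\gamma.\label{eq:B}
\end{align}
Indeed, let $S:=B\cup\{f\ne0\}$. By \eqref{eq:conf}, we have
$\av{\one_S}\geq1-\lambda-\theta$ on $V\cap\Sigma$. So
$(V,\emptyset,\pm\one_S,\pm1,\lambda+\theta)$ are configurations. Both their
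scores are at most $p$; taking the mean and using convexity and
$\theta/s\le t$, we get \eqref{eq:A}. Moreover, $(V,f-\one_B)$ is a test with
loss at most $\gamma\le\lambda_0$, and on $V\cap\Sigma$
\[
\av f-\av{\one_B}\le c\,\av{|f|}+c\,\av{\one_B}=c\,\av{\one_S}\le c+\gamma .
\]
So \eqref{eq:B} follows from (G2).

\smallskip
\textit{Step 2: the choice of the tails.} For every $j$, choose a
configuration $(V_j,B_j,f_j,c_j,\lambda_j)$ of level $l-1$ whose score for
$F\circ J_j$ is at least $p-2\delta$. Put
\[
v_j:=J_j(0,f_j),\qquad w_j:=J_j(0,\one_{B_j}),\qquad
x_j:=J_j(\one_{V_j},0)+tv_j-sw_j .
\]
Then
\begin{equation}\label{eq:xj}
F(x_j)\geq p+tc_j+\lambda_j/s-2\delta\geq p+\lambda_j/s-2t .
\end{equation}
In particular $\lambda_j\le3Ms$, so $\lambda_j+\theta\le\gamma$. Hence
\eqref{eq:A} and \eqref{eq:B} apply to the image of this configuration under
$J_j$.

Let $u_j\in\partial F(x_j)$; then $\|u_j\|\le M$. By \eqref{eq:A} and
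\eqref{eq:xj} we have $u_j(sw_j-tv_j)\le3t$, whence
\[
u_j(w_j)\le(3+M)s\le\gamma .
\]
By \eqref{eq:B} and the inequality $F(x_j)\geq-2t$, we have
\[
u_j(v_j-w_j)\le u_j(tv_j-sw_j)+c_j+\eta+\gamma+2t\le c_j+\eta+2\gamma ,
\]
because $\|tv_j-sw_j\|\le s$ and $Ms+2t\le\gamma$. Adding the last two
estimates, we obtain $u_j(v_j)\le c_j+\eta+3\gamma$.

For $j\geq N$, split $[2^j]$ into $2^N$ sets $I$ of size $\theta2^j$. The
vectors $J_j^If_j$ add up to $v_j$. So one of these sets, say $I_j$, satisfies
\begin{equation}\label{eq:tail}
u_j\bigl(J_j^{I_j}f_j\bigr)\le\theta\,(c_j+\eta+3\gamma).
\end{equation}
For $j<N$ put $I_j:=\{1\}$. Choose a finite colouring in which the integers
$j<N$ have a colour of their own, and in which $c_j$ and $\lambda_j/s$ vary by
at most $\delta$ on each of the other colours. Let $\alpha$ be given by Fact
\ref{fact:select}, and put
\[
c:=\sup_{j\in A_\alpha}c_j,\qquad\lambda:=\sup_{j\in A_\alpha}\lambda_j,\qquad
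d:=p+\lambda/s+t(1-\theta)c .
\]
Then $\lambda+\theta\le\gamma$. For $j\in A_\alpha$ we have $j\geq N$, the
tuple $(V_j,B_j,f_j,c,\lambda)$ is a configuration, and by \eqref{eq:xj}
\begin{equation}\label{eq:xj2}
F(x_j)\geq d+t\theta c-4\delta .
\end{equation}

We can now define
\[
x:=\bigl(\one_{U_\alpha},\,-sE_\alpha\one_{\widehat T\times\{-1,1\}}\bigr),
\qquad\Phi(e,h):=(0,E_\alpha y),
\]
where
\[
y(\tau,\nu):=(s+\nu t)\,e(\tau),\qquad y(z,\nu):=t\,h(z)\qquad
(\tau\in\widehat T,\ z\in Z,\ \nu=\pm1).
\]
Clearly $\|x\|\le1$ and $\|\Phi\|\le2s$.

\smallskip
\textit{Step 3: the lower estimate.} Let $\sigma\in\Sigma$ and choose
$j\in A_\alpha$ with $\sigma_j=\sigma$. By \eqref{eq:pi}, the vector
$x+\Phi e_\sigma$ agrees on $\Delta_j$ with $x_j-tJ_j^{I_j}f_j$. By the
subgradient inequality and Fact \ref{fact:select},
\[
F(x+\Phi e_\sigma)\geq F(x_j)-t\,u_j\bigl(J_j^{I_j}f_j\bigr)-\delta .
\]
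Using \eqref{eq:tail}, \eqref{eq:xj2} and $\delta=\gamma t\theta$, we get
\begin{equation}\label{eq:low}
F(x+\Phi e_\sigma)\geq d-t\theta(\eta+8\gamma)\geq p+\lambda/s-2t .
\end{equation}

\smallskip
\textit{Step 4: the upper estimates.} Let $(V,f)$ be a test with value $c'$
and loss $\lambda'$. Define a compact open set $\tilde B\subseteq Z_l$ and a
pattern $\tilde f$ on $Z_l$ by
\[
\one_{\tilde B}:=E_\alpha\one_{(\widehat T\setminus V)\times\{-1,1\}},\qquad
\tilde f:=E_\alpha\varphi,
\]
where $\varphi(\tau,\nu):=\nu\one_V(\tau)$ and $\varphi(z,\nu):=f(z)$. Then
$\tilde f$ vanishes on $\tilde B$ and
\[
x+\Phi(\one_V,f)=(\one_{U_\alpha},\,t\tilde f-s\one_{\tilde B}).
\]
Put $c'':=(1-\theta)c+\theta c'\in[-1,1]$. We claim that
\begin{equation}\label{eq:newconf}
\bigl(U_\alpha,\ \tilde B,\ \tilde f,\ \min\{1,c''+2\theta\lambda'\},\
\lambda+\theta\lambda'\bigr)
\end{equation}
is a configuration of level $l$.

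If $(j,\sigma)\in\Sigma_l\setminus U_\alpha$, then either $j\notin A_\alpha$
or $\sigma\notin V_j$. In both cases $R_{(j,\sigma)}$ misses the domain of
$\pi_\alpha$. So $\tilde f$ and $\one_{\tilde B}$ live over $U_\alpha$. It
remains to check \eqref{eq:conf} at the points $(j,\sigma)$ with
$j\in A_\alpha$ and $\sigma\in V_j\cap\Sigma$. Below, the averages of
$\tilde f$, $|\tilde f|$, $\one_{\tilde B}$ are evaluated at $(j,\sigma)$, and
those of $f_j$, $|f_j|$, $\one_{B_j}$ at $\sigma$.

If $\sigma_j\notin V$, then $f$ vanishes on $R_{\sigma_j}$. Hence $\tilde f$
vanishes on $R_{(j,\sigma)}$, and
\[
\av{\one_{\tilde B}}=\av{\one_{B_j}}+(1-\theta)\av{|f_j|}
\geq(1-\theta)(1-\lambda).
\]
So \eqref{eq:conf} holds. If $\sigma_j\in V$, then, since the fibres of
$\phi_j$ have equal size,
\[
\av{\one_{\tilde B}}=\av{\one_{B_j}},\qquad
\av{|\tilde f|}=\kappa\,\av{|f_j|},\qquad
\av{\tilde f}=(1-\theta)\av{f_j}+\theta\,\av f(\sigma_j)\,\av{|f_j|}
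\le c''\,\av{|f_j|},
\]
where $\kappa:=1-\theta+\theta\,\av{|f|}(\sigma_j)\in[1-\theta\lambda',1]$.
The first two formulas give the first inequality in \eqref{eq:conf}. Since
$\kappa\geq\frac12$, we have $c''/\kappa\le c''+2\theta\lambda'$. Together with
$\av{\tilde f}\le\av{|\tilde f|}$, this gives the second inequality, and the
claim is proved.

The score of \eqref{eq:newconf} is at most $p$. Therefore
\begin{equation}\label{eq:up}
F\bigl(x+\Phi(\one_V,f)\bigr)\le d+t\theta\bigl(c'+(2+s^{-3})\lambda'\bigr).
\end{equation}

The same verification applies to $V=\emptyset$ and $f=0$, where only the case
$\sigma_j\notin V$ occurs. It shows that $x$ is the vector of a configuration
$(U_\alpha,\tilde B,0,-1,\lambda)$. By convexity, \eqref{eq:A}, \eqref{eq:B}
and the inequality $\eta+\gamma\le\frac12$,
\begin{equation}\label{eq:centre}
F(x)\le(1-s)F(\one_{U_\alpha},0)+sF(\one_{U_\alpha},-\one_{\tilde B})
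\le p+\lambda/s+t-s/2 .
\end{equation}

\smallskip
\textit{Step 5: conclusion.} Since $3t\le s/4$, assertion (b) follows from
\eqref{eq:low} and \eqref{eq:centre}. The same two inequalities show that the
convex Lipschitz function
\[
G'(y):=\frac{F(x+\Phi y)-d}{t\theta}+\eta+8\gamma
\]
satisfies (G1). By \eqref{eq:up}, it satisfies (G2) with the constant
$\eta+9\gamma\le\eta'$, for tests with loss at most $\gamma/(2+s^{-3})$. This
proves (a). Finally, if $\|y\|\le2$, then by \eqref{eq:low}
\[
F(x+\Phi y)\geq F(x+\Phi e_\sigma)-6Ms\geq-2t-6Ms\geq-\gamma\geq-\varepsilon,
\]
which is (c).
\end{proof}

It remains to iterate the proposition and to look at the limit point.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $D$, fix $n>100D$ and extend $|\cdot|_n$ to an equivalent norm
$|\cdot|$ on $C(K)=X\oplus\R$. Let $g$ be a norm with
$|\cdot|\le g\le D|\cdot|$. From now on we consider only its restriction to $X$.

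Put $\eta_m:=\frac12-2^{-m-2}$. We construct vectors $z_m\in X$, operators
$\Psi_m:X\to X$ with $\|\Psi_m\|\le2^{-m}$, and numbers $a_m>0$, $b_m\in\R$,
such that
\[
G_m(y):=a_m\,g(z_m+\Psi_my)+b_m
\]
is $\eta_m$-good. For $m=0$ we take $z_0:=0$ and use Lemma \ref{lem:start}.
Given $G_m$, we apply Proposition \ref{prop:step} with $\eta'=\eta_{m+1}$, with
an arbitrary $L_0$, and with
\[
\varepsilon_m:=\min\Bigl\{\frac14,\ \frac1{(m+1)a_m},\
\frac{|G_m(0)|}3\Bigr\}.
\]
We obtain $s_m$, $x_m$ and $\Phi_m$, and we set
\[
z_{m+1}:=z_m+\Psi_mx_m,\qquad\Psi_{m+1}:=\Psi_m\Phi_m .
\]
The numbers $a_{m+1}$ and $b_{m+1}$ are provided by (a).

Since $\|\Phi_m\|\le\frac12$, the sequence $\{z_m\}$ converges to some
$z\in X$, and
\begin{equation}\label{eq:limit}
z=z_m+\Psi_my_m,\qquad y_m=x_m+\Phi_my_{m+1},\qquad\|y_m\|\le2,
\end{equation}
where $y_m:=x_m+\Phi_mx_{m+1}+\Phi_m\Phi_{m+1}x_{m+2}+\cdots$. By (c),
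\begin{equation}\label{eq:gz}
a_m\,g(z)+b_m=G_m(y_m)\geq-\varepsilon_m>G_m(0)+\varepsilon_m .
\end{equation}
For $m=0$ we have $G_0(0)=b_0$, so $z\ne0$.

Assume that $g$ is twice G\^ateaux differentiable at $z$. Then
\[
\omega(h):=\sup_{0<r\le1}\frac{g(z+rh)+g(z-rh)-2g(z)}{r^2}
\]
is finite for every $h\in X$. The function $\omega$ is convex and lower
semicontinuous, so by Baire's theorem it is bounded near $0$ (this observation
is standard, cf.\ \cite{bn}). Thus, for $u\in\partial g(z)$, there is $Q>0$
such that
\[
0\le g(z+h)-g(z)-u(h)\le Q\|h\|^2
\]
for all sufficiently small $h$. By \eqref{eq:limit}, the points $z_{m+1}$ and
$z_{m+1}+\Psi_{m+1}e_\sigma$ lie within distance $3\|\Psi_{m+1}\|$ of $z$.
This distance tends to $0$ and is at most $6s_m$. So for large $m$ and all
$\sigma\in\Sigma$, assertion (b) yields
\[
\frac{s_m}{4a_m}\le g(z_{m+1}+\Psi_{m+1}e_\sigma)-g(z_{m+1})
\le u(\Psi_{m+1}e_\sigma)+36Qs_m^2 .
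\]
The vectors $e_\sigma$ are isometrically equivalent to the unit vector basis
of $c_0$, so they form a weakly null sequence. It follows that
\[
1\le144\,Q\,a_ms_m\le\frac{144\,Q}{m+1}
\]
for all large $m$, which is impossible.
\end{proof}

\section{Final remarks}

A norm is \textit{polyhedral} if the unit ball of each finite-dimensional
subspace is a polytope. Fonf, Pallares, Smith and Troyanski
\cite[Theorem 11]{fpst} proved that $C(K)$ has an equivalent polyhedral norm
whenever $K$ is a $\sigma$-discrete compact space. Our example shows that the
polyhedral approximation theorem of \cite{dfh2} also fails without
separability.

We need Fonf's structure theorem \cite[Theorem 1.4]{fonf} (see also
\cite{ddrs}): the unit sphere of a polyhedral Banach space is covered by faces
that have nonempty interior relative to a supporting hyperplane. Consequently,
if $(H,g)$ is a polyhedral Banach space and $0\ne z\in H$, then there is
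$v\in H^*$ such that $v(z)=g(z)$ and $v=g$ on a nonempty open subset of $H$.

\begin{prop}\label{prop:poly}
Let $D\geq1$ and $n>100D$. No norm $g$ on $X$ with
$|\cdot|_n\le g\le D|\cdot|_n$ is polyhedral. In particular, the norms
$|\cdot|$ in Theorem \ref{thm:main} can be chosen so that none of the norms
$g$ there is polyhedral.
\end{prop}

\begin{proof}
For every $w\in X$ fix $u_w\in\partial g(w)$; since $g$ is a norm,
$u_w\le g$. Let $0=r_0,r_1,r_2,\dots$ enumerate the rationals. We repeat the
construction in the proof of Theorem \ref{thm:main}, now making use of the
freedom in the choice of $L_0$.

At step $m$, let $S_m$ be the finite set of linear combinations of
$z_0,\dots,z_m$ with coefficients in $\{r_0,\dots,r_m\}$. As $X$ is the
$c_0$-sum of the spaces $X_L$, we can choose $L_0$ such that, for $L\geq L_0$
and $w\in S_m$, the functional $a_mu_w\circ\Psi_m$ has norm at most
$\varepsilon_m/2$ on $X_L$. By \eqref{eq:limit}, $y_m$ belongs to such a space
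$X_L$. So for $w\in S_m$, by \eqref{eq:gz},
\[
a_mu_w(z)+b_m\le a_m\,g(z_m)+b_m+\varepsilon_m
=G_m(0)+\varepsilon_m<a_m\,g(z)+b_m .
\]
Thus $u_w(z)<g(z)$ for every $w\in S:=\bigcup_mS_m$.

The set $S$ is dense in the closed linear span $H$ of the vectors $z_m$, and
$0\ne z\in H$. Suppose that $g$ is polyhedral, and take $v\in H^*$ as above.
Some $w\in S$ has a neighbourhood in $H$ on which $g=v$. Then $u_w|_H=v$, and
so $u_w(z)=g(z)$, a contradiction.
\end{proof}

Since $D$ is arbitrary in these results, they also have an isomorphic
consequence.

\begin{cor}
There is a sequence of Banach spaces, each with an equivalent
$C^\infty$-smooth norm and an equivalent polyhedral norm, whose $c_0$-sum has
neither an equivalent twice G\^ateaux differentiable norm nor an equivalent
polyhedral norm.
\end{cor}

\begin{proof}
Take the spaces $(X,|\cdot|_n)$, $n\in\N$. They have the required norms by
\cite{haha} and \cite{fpst}. After scaling, an equivalent norm $g$ on their
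$c_0$-sum satisfies $|\cdot|_n\le g\le D|\cdot|_n$ on the $n$-th summand, with
$D$ independent of $n$. For $n>100D$, the proof of Theorem \ref{thm:main} and
Proposition \ref{prop:poly} apply to this summand.
\end{proof}

The order of smoothness in Theorem \ref{thm:main} cannot be lowered to $C^1$.
Indeed, $C(K)^*$ has an equivalent dual LUR norm by a theorem of Raja
\cite{raja}, so every equivalent norm on $C(K)$ is a limit of $C^1$-smooth
norms. For this reason the example says nothing about the general problem for
$k=1$. The obstruction also disappears if the approximating function is not
required to be convex, because every continuous function on $C(K)$ is a
uniform limit of $C^\infty$-smooth functions \cite{haha}.

Finally, the space $K$ was built in $\omega_1$ stages, so that every sequence
of patterns would be available. We do not know whether there is such an
example of countable Cantor--Bendixson height.

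\end{document}
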